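\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\ZZ}{\mathrm{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\mathfrak{S}}

\title[Bounds on the number of families of varieties]
{Bounds on the number of families of higher-dimensional varieties of bounded volume and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

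\begin{document}

\begin{abstract}
We prove that in every dimension $n\ge 3$ the moduli space of complex varieties of general type of volume at most $v$ has between $v^{cv}$ and $v^{Cv}$ irreducible components, for large $v$ and positive constants $c,C$ depending only on $n$. There is no restriction on the singularities of the canonical models. The earlier bound through Chow varieties is $v^{O(v^{n+1})}$, and it applies to manifolds with ample canonical bundle.

The proof uses the principle of Basu and Parida that algebraic conditions restricted to a variety should be counted by the degree and dimension of that variety, regardless of the ambient dimension. We apply it to Severi varieties of plane curves, after showing that a variety can be recovered birationally from a single curve section by linear algebra.

The upper bound holds, in a suitable form, in every Kodaira dimension. We give applications to projective varieties of given degree, to polarized Calabi--Yau varieties, and to the Iitaka--Severi problem.
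\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth complex projective variety of dimension $n$. For a divisor $B$ on $X$ we write
\[
\vol(B)=\limsup_{m\to\infty}\frac{h^0(X,mB)}{m^n/n!},\qquad \vol(X)=\vol(K_X).
\]
The number $\vol(X)$ is a birational invariant, and $X$ is \emph{of general type} if it is positive. The birational class of such an $X$ is represented by its canonical model $\operatorname{Proj}\bigoplus_m H^0(X,mK_X)$ \cite{BCHM}. Canonical models of given dimension and volume have a quasi-projective coarse moduli space \cite[Chapters 1 and 8]{KolFam}. We denote by $\M_n(v)$ the disjoint union of these spaces over all volumes at most $v$, and by
\[
\iota_n(v)
\]
the number of irreducible components of $\M_n(v)$.

By a \emph{smooth family} we mean a smooth projective morphism $\X\to T$ with connected fibers, where $T$ is smooth, irreducible and quasi-projective. For a class $\mathcal C$ of varieties, $\nu(\mathcal C)$ denotes the least number of smooth families such that every member of $\mathcal C$ is birational to a fiber of one of them.

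\subsection{Background and prior work}
The moduli space of curves of given genus is irreducible, so $\iota_1(v)$ grows linearly. In higher dimension even the finiteness of $\iota_n(v)$ is deep. It follows by Noetherian induction from the next theorem of Hacon and McKernan, Takayama, and Tsuji.

\begin{thmx}\cite{HM,Tak,Tsu}\label{thmx:HM}
For each $n$ there is an integer $r_n$ such that $|r_nK_X|$ defines a birational map onto its image for every smooth projective $n$-fold $X$ of general type.
\end{thmx}

The problem of finding the rate of growth of the number of components was taken up for surfaces by Catanese.

\begin{thmx}\cite[p.~592]{Cat92}
The moduli space of surfaces of general type with $K^2=y\geq 3$ and given $\chi$ has at most $y^{77y^2}$ irreducible components containing regular surfaces.
\end{thmx}

Constructions giving many components are due to Manetti \cite{Man}, Chang \cite{Cha}, and L\"onne and Penegini \cite{LP}, among others. In arbitrary dimension the standard source of upper bounds is the following estimate of Koll\'ar, which we quote in asymptotic form.

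\begin{thmx}\cite[I.3.28]{KolRat}\label{thmx:Chow}
For fixed $n$ and $N$, the Chow variety of $n$-dimensional cycles of degree $D$ in $\PP^N$ has at most $D^{O(D^{n+1})}$ irreducible components.
\end{thmx}

\begin{remark}\label{rem:smooth}
A manifold with ample canonical bundle and volume at most $v$ embeds in $\PP^{2n+1}$ with degree $O(v)$. Hence such manifolds have at most $v^{O(v^{n+1})}$ deformation types. See \cite{Hei,DD} for effective results obtained in this way.
\end{remark}

\begin{remark}\label{rem:index}
For $n\ge3$ this argument does not bound $\iota_n(v)$. Canonical models have unbounded Cartier index, so no fixed multiple of $K_X$ embeds them all. Theorem~\ref{thmx:HM} does provide birational models of degree $O(v)$. But one component of a Chow variety can contain models of varieties from many components of $\M_n(v)$; for instance, all hypersurfaces of degree $D$ lie in a single one. We know of no published estimate for the growth of $\iota_n(v)$ from above when $n\geq 3$.
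\end{remark}

The exponent in Theorem~\ref{thmx:Chow} comes from the number of coefficients of a Chow form, that is, from the dimension of an ambient space. Basu and Parida showed how to remove the ambient dimension from counting problems of this kind.

\begin{thmx}\cite[Theorem 1]{BP}\label{thmx:BP}
Let $V\subset\C^N$ be an algebraic set of dimension $p$. For $s$ polynomials of degree at most $e$, the Zariski closures of the realizations on $V$ of their zero-nonzero patterns have total degree at most $\deg V\cdot\sum_{i\le p}\binom si e^i$.
\end{thmx}

They combine such estimates with generic projections to hypersurfaces, and apply them to metric entropy and to lower bounds in complexity theory. Moduli problems are not considered in \cite{BP}.

\subsection{Basic definitions and notation}
We work over $\C$. Varieties are irreducible and subvarieties are closed. The degree of an algebraic set is the sum of the degrees of its irreducible components. The zero set of a polynomial $h$ is $\ZZ(h)$.

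We put $S=\C[X_0,\dots,X_{n+1}]$ and write $S_D$ for its part of degree $D$. A form $F\in S_D$, $D\geq 1$, is \emph{admissible} if it is irreducible and its coefficient of $X_{n+1}^D$ is nonzero.

Throughout, $v\ge2$, and all implied constants depend only on $n$.

\subsection{Summary of main contributions}
We show that $\log\iota_n(v)=\Theta(v\log v)$ for every $n\ge3$ (Theorem~\ref{thm:gt}). The upper bound is a special case of a bound for arbitrary projective varieties (Theorem~\ref{thm:main}).

\subsubsection{Methods}
Theorem~\ref{thmx:BP} suggests looking for a parameter variety of dimension $O(v)$ and degree $v^{O(v)}$ on which all relevant conditions have degree $v^{O(1)}$. The Severi variety of plane curves whose degree and geometric genus are $O(v)$ has this dimension and degree, although its ambient dimension is of order $v^2$. There are two obstacles to using it.
\begin{enumerate}[(a)]
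\item It parametrizes curves, whereas we must count $n$-folds. We show that the equation of a hypersurface model of $X$ is determined, through linear algebra of polynomial size, by one curve of genus $O(v)$ together with $O(v)$ further parameters. Describing a projected variety by a presentation matrix of a module of sections is a classical device (see \cite{Cat84}). The point here is that the matrix can be read off from the curve.
\item The resolutions of the members of an irreducible system of hypersurfaces need not form a family. We show that they do, up to birational equivalence, outside one hypersurface of polynomial degree in the parameter variety. For this we carry out over a base the proof of the weak Hironaka theorem by Bogomolov and Pantev \cite{BoP} (see also \cite{AdJ}). The singularities of canonical models never enter the argument.
\end{enumerate}

\subsubsection{Tightness}
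The upper bounds in Theorems~\ref{thm:main} and \ref{thm:gt} are optimal up to the constant in the exponent. The lower bound adapts the argument by which Burger, Gelander, Lubotzky and Mozes count hyperbolic manifolds \cite{BGLM} (see also \cite{Gel}). We claim no new idea for that half.

\subsubsection{Applications}
We bound the number of families of projective varieties of given degree, by a quantity that decreases as the ambient dimension grows (Corollary~\ref{cor:degree}). We also treat polarized Calabi--Yau varieties (Corollary~\ref{cor:CY}), and count the varieties of general type dominated by a given one (Theorem~\ref{thm:IS}).

Section~\ref{sec:main} contains the main statements and Section~\ref{sec:app} the applications. All proofs are in Section~\ref{sec:proofs}, and Section~\ref{sec:open} lists some questions.

\section{Upper bounds on the number of families}\label{sec:main}

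\subsection{Bound for arbitrary projective varieties}
\begin{definition}
Let $\mathcal P_n(v)$ be the class of smooth projective $n$-folds $X$ carrying a divisor $L$ such that $|L|$ is base point free, the morphism defined by $|L|$ is birational onto its image, and
\[
\vol\bigl(K_X+(n+3)L\bigr)\le v.
\]
\end{definition}

\begin{theorem}\label{thm:main}
For every $n\ge2$ we have $\nu(\mathcal P_n(v))\le v^{O(v)}$.
\end{theorem}

\subsection{Bound for varieties of general type}
Let $\mathcal G_n(v)$ be the class of smooth projective $n$-folds with $0<\vol(X)\le v$.

\begin{theorem}\label{thm:gt}
For every $n\ge3$ there are constants $c,C>0$ such that, for all large $v$,
\[
v^{cv}\le\iota_n(v)\le\nu(\mathcal G_n(v))\le v^{Cv}.
\]
Moreover, among $n$-dimensional projective manifolds with $K_X$ ample and $K_X^n\le v$, the numbers of deformation types, of diffeomorphism types, and of fundamental groups all lie between $v^{cv}$ and $v^{Cv}$.
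\end{theorem}

\begin{remark}[Tightness]
The proof shows that every member of $\mathcal G_n(v)$ is birational to a member of $\mathcal P_n(O(v))$. So the lower bound in Theorem~\ref{thm:gt} also shows that Theorem~\ref{thm:main} is tight.
\end{remark}

\begin{remark}
The constant in Theorem~\ref{thm:main} is effective, and $C$ is effective in terms of $n$ and $r_n$. The arguments also run for $n=2$, but our subject is the range $n\geq3$, where the difficulty of Remark~\ref{rem:index} occurs.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Projective varieties of given degree}
\begin{corollary}\label{cor:degree}
Let $N>n\ge2$, and let $\mathcal C$ be the class of $n$-dimensional subvarieties of $\PP^N$ of degree $D$ that lie in no hyperplane. Then
\[
\nu(\mathcal C)\le D^{O\left(D^{n+1}/(N-n)^n\right)}.
\]
\end{corollary}

The varieties may have arbitrary singularities. When $N-n$ is proportional to $D$, the bound is $D^{O(D)}$.

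\subsection{Polarized Calabi--Yau varieties}
Here a Calabi--Yau variety is a normal projective variety with canonical singularities and torsion canonical class. Birkar proved the following analog of Theorem~\ref{thmx:HM}.

\begin{thmx}\cite{Bir}\label{thmx:Birkar}
For each $n$ there is an integer $m$ such that $|mB|$ defines a birational map for every big Weil divisor $B$ on a Calabi--Yau variety of dimension $n$.
\end{thmx}

\begin{corollary}\label{cor:CY}
Let $\mathcal C$ be the class of Calabi--Yau varieties of dimension $n\ge2$ that carry a big Weil divisor of volume at most $v$. Then $\nu(\mathcal C)\le v^{O(v)}$.
\end{corollary}

\subsection{The Iitaka--Severi problem}
Let $\mathrm{IS}(X)$ be the set of subfields of finite index in $\C(X)$ that are function fields of varieties of general type. It is finite by the work of Maehara \cite{Mae} and Theorem~\ref{thmx:HM}. The bounds that we know in higher dimension rest on the complexity of Chow varieties \cite{Hei,GP}, and their exponents are higher powers of the volume. For curves of genus $g$, Tanabe \cite{Tan} proved a bound of the form $g^{O(g)}$. A bound of this form holds in every dimension.

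\begin{theorem}\label{thm:IS}
If $X\in\mathcal G_n(v)$, then $\mathrm{IS}(X)$ has at most $v^{O(v)}$ elements.
\end{theorem}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $v$ is an integer. We begin with the results that will be quoted.

\subsubsection{Vanishing, Severi varieties and resolution}
If $B$ is nef and big on a smooth projective variety $X$, then $H^i(X,K_X+B)=0$ for $i>0$; equivalently, $H^i(X,-B)=0$ for $i<\dim X$ (Kawamata--Viehweg). If $\varphi$ is a morphism from $X$ that is generically finite onto its image, then $R^i\varphi_*\omega_X=0$ for $i>0$ (Grauert--Riemenschneider). See \cite[\S4.3]{Laz}.

Let $R=\C[Y_0,Y_1,Y_2]$. Let $V_{d,g}\subset R_d$ be the closure of the set of irreducible forms that define nodal curves of geometric genus $g$. It has dimension $3d+g$. Its degree is the number $N_{d,g}$ of such curves through $3d+g-1$ general points \cite{Har,CH}. Brugall\'e and Mikhalkin computed this number combinatorially, and we use the formulation of Fomin and Mikhalkin.

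\begin{thmx}\cite{BM}, \cite[\S1.2]{FM}\label{thmx:floor}
The number $N_{d,g}$ is a sum over the connected multigraphs on $\{1,\dots,d\}$ with $d+g-1$ edges, each directed towards its larger endpoint and carrying a positive integer weight, in which at every vertex the outgoing weight minus the incoming weight is at most $1$. Each graph contributes the product of the squares of its weights times its number of markings. The markings are equivalence classes of certain linear orders on a set with $3d+g-1$ elements.
\end{thmx}

In such a graph the edges leaving $\{1,\dots,i\}$ have total weight at most $i$. So every weight is at most $d$, and there are at most $(d^3)^{d+g-1}$ graphs. Therefore
\begin{equation}\label{eq:severi}
\deg V_{d,g}\le d^{\,5(d+g)}\,(3d+g)!.
\end{equation}

A \emph{pair} $(X,B)$ consists of a reduced equidimensional scheme $X$ of finite type over $\C$ and a nowhere dense closed subset $B$.

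\begin{thmx}\cite[Theorems 3.35 and 3.36]{KolRes}\label{thmx:res}
One can assign to each pair a projective birational morphism $\mathcal R(X,B)\to X$ with the following properties. The source is smooth and the preimage of $B$ is a simple normal crossing divisor. The morphism is an isomorphism over the smooth locus of $X\setminus B$. The assignment commutes with pullback by smooth morphisms. In particular, group actions on $(X,B)$ lift.
\end{thmx}

\subsubsection{Outline of the proof of Theorem~\ref{thm:main}}
The proof rests on two propositions. The first replaces $X$ by data on a curve.

\begin{proposition}[Reduction to a curve]\label{prop:curve}
Every $X\in\mathcal P_n(v)$ is birational to $\ZZ(F)\subset\PP^{n+1}$, for an admissible form $F$ of degree $D\le v$ that arises as follows. There are
\begin{enumerate}[(a)]
\item a smooth projective curve $C$ of genus at most $g_0=(n+1)^nv+n$,
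\item divisors $A,L$ on $C$ of degree at most $v$, with $H^0(C,A)\neq0$, and
\item sections $x_0,\dots,x_{n+1}\in H^0(C,L)$,
\end{enumerate}
such that, if $Q$ is the kernel of the map $H^0(C,A)\otimes S_1\to H^0(C,A+L)$ given by $s\otimes X_i\mapsto sx_i$, then
\begin{equation}\label{eq:recover}
\{\Phi\in S_D\mid H^0(C,A)\otimes\Phi\subset Q\cdot S_{D-1}\}=\C F.
\end{equation}
\end{proposition}

The second turns a system of hypersurfaces into a smooth family.

\begin{proposition}[Simultaneous smooth models]\label{prop:family}
Let $W\subset\C^N$ be a subvariety. Let $F_w\in S_D$ have coefficients that are polynomials in $w$ of degree at most $e$, where $e\geq1$. There is a polynomial $h$ of degree $(D+e)^{O(1)}$, not identically zero on $W$, with the following property.

Suppose that $F_w$ is admissible for some $w\in W\setminus\ZZ(h)$. Then there are a smooth family $\X\to T$ and a surjective morphism $T\to W\setminus\ZZ(h)$ such that an open subset of $\X$, dense in every fiber, is isomorphic over $T$ to an open subset of $\{F_t=0\}\subset T\times\PP^{n+1}$. In particular, $\ZZ(F_w)$ is birational to a fiber of $\X$ whenever $h(w)\neq0$ and $F_w$ is admissible.
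\end{proposition}

We will parametrize the data of Proposition~\ref{prop:curve} by a point of a Severi variety and $O(v)$ further coordinates. We then solve \eqref{eq:recover} by Cramer's rule and apply Proposition~\ref{prop:family}. This works off a hypersurface of degree $v^{O(1)}$, and on each component of that hypersurface we start again. B\'ezout's inequality bounds the number of pieces.

\subsubsection{Proof of Proposition~\ref{prop:curve}}
\begin{proof}
Let $L$ be as in the definition of $\mathcal P_n(v)$, and write $K=K_X$. Take general sections $x_0,\dots,x_{n+1}$ of $L$. They define a morphism $\varphi\colon X\to\PP^{n+1}$, birational onto a hypersurface $\ZZ(F)$ of degree $D=L^n$. Since $x_0,\dots,x_n$ have no common zero, $F$ is admissible.

\emph{A linear presentation.} Put $\mathcal F=\varphi_*\OO_X(K+(n+1)L)$. By the two vanishing theorems,
\[
H^i(\mathcal F(-i))=H^i(X,K+(n+1-i)L)=0\qquad(1\le i\le n).
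\]
Higher cohomology vanishes for dimension reasons, so $\mathcal F$ is $0$-regular. Hence the graded $S$-module
\[
M=\bigoplus_{j\ge0}H^0(\mathcal F(j))=\bigoplus_{j\ge0}H^0(X,K+(n+1+j)L)
\]
has Castelnuovo--Mumford regularity $0$ \cite[Chapter 4]{Eis}. It is therefore generated by $M_0\neq0$, with linear relations:
\[
M=(M_0\otimes S)/Q'S,\qquad Q'=\ker(M_0\otimes S_1\to M_1).
\]
A form $\Phi$ annihilates $M_0$ exactly when $\Phi(x_0,\dots,x_{n+1})=0$. Thus
\begin{equation}\label{eq:recoverX}
\{\Phi\in S_D\mid M_0\otimes\Phi\subset Q'\cdot S_{D-1}\}=\C F.
\end{equation}

\emph{Restriction to a curve.} Replacing $X$ by a higher smooth model, and $L$ by its pullback, changes neither $M$ nor $\vol(K+(n+3)L)$. So we may assume that
\[
|K+(n+1)L|=|A|+\Xi,
\]
where $|A|$ is base point free and $\Xi$ is the fixed divisor. Dividing by the equation of $\Xi$ identifies $M_0$ with $H^0(X,A)$. It identifies $Q'$ with the kernel of $H^0(X,A)\otimes S_1\to H^0(X,A+L)$.

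Put $H=A+2L$, which is big and base point free. For $0\le i\le n-1$, let $X^{(i)}$ be the intersection of $i$ general members of $|H|$, chosen successively, and let $C=X^{(n-1)}$. By Bertini's theorem each $X^{(i)}$ is smooth and irreducible. The restrictions of $L$ and $H$ to it are nef and big, because $L^{n-i}H^i\ge L^n>0$.

Let $B$ be $A$ or $A+L$, so that $B-H$ is $-2L$ or $-L$. For $i\le n-2$, the groups $H^0$ and $H^1$ of $B-H$ on $X^{(i)}$ vanish. Hence each restriction $H^0(X^{(i)},B)\to H^0(X^{(i+1)},B)$ is bijective, and
\[
H^0(X,A)\cong H^0(C,A),\qquad H^0(X,A+L)\cong H^0(C,A+L).
\]
So \eqref{eq:recoverX} gives \eqref{eq:recover} for the restrictions of $A$, $L$ and the $x_i$ to $C$.

\emph{Degrees and genus.} Since $K+(n+3)L\sim H+\Xi$, we have $H^n\le v$. The numbers $D$, $A\cdot C$ and $L\cdot C$ are all at most $H^n$.

Let $g$ be the genus of $C$. For $i\le n-2$, adjunction and vanishing give
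\[
H^1\bigl(X^{(i)},K+(n-1)H\bigr)=H^1\bigl(X^{(i)},K_{X^{(i)}}+(n-1-i)H\bigr)=0.
\]
Thus $H^0(X,K+nH)$ maps onto $H^0(C,K_C+H)$, which has dimension $g-1+H^n\ge g$.

The divisor $K+nH-L$ is linearly equivalent to an effective divisor. So $|K+nH|$ maps $X$ onto a nondegenerate variety of dimension $n$. The degree of this image is at least $h^0(K+nH)-n$ and at most $\vol(K+nH)$. Finally,
\[
(n+1)\bigl(K+(n+3)L\bigr)-(K+nH)\sim n\Xi+(n+3)L,
\]
so $\vol(K+nH)\le(n+1)^nv$. It follows that $g\le g_0$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:family}}
Let $T$ be a smooth quasi-projective variety. A pair $(X,B)$ over $T$ is \emph{locally trivial} if $X$ is covered by \'etale maps $X'\to X$, each admitting an \'etale $T$-morphism $X'\to X_0\times T$ for some pair $(X_0,B_0)$, such that $B$ and $B_0\times T$ have the same preimage in $X'$.

Such a pair is \emph{good} if $X$ is projective over $T$ and every $(X_0,B_0)$ can be taken to be $(\A^m,\{y_1\cdots y_a=0\})$ with $a\geq0$. A $T$-scheme with an action of a finite group over $T$ is \emph{compactifiable} if it is equivariantly isomorphic to $X\setminus B$ for a good pair on which the group acts.

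\begin{lemma}\label{lem:loc}
Let $(X,B)$ be locally trivial and projective over $T$. Then $\mathcal R(X,B)$, with the preimage of $B$, is a good pair. An open subset of $X$ that is dense in every fiber has a preimage with the same property.
\end{lemma}
\begin{proof}
The maps $X'\to X$ and $X'\to X_0$ are smooth. By Theorem~\ref{thmx:res}, the morphism $\mathcal R(X,B)\to X$ is \'etale locally the pullback of $\mathcal R(X_0,B_0)\times T\to X_0\times T$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\widetilde U\to U$ be a compactifiable $G$-torsor and $U'\to U$ a $G'$-torsor, with $G,G'$ finite. Then the $(G\times G')$-torsor $\widetilde U\times_UU'$ is compactifiable.
\end{lemma}
\begin{proof}
Write $\widetilde U=X\setminus B$ with $(X,B)$ good. Let $X_1$ be the normalization of $X$ in $\widetilde U\times_UU'$, and let $B_1$ be the preimage of $B$. Then $X_1$ is finite over $X$, and $G\times G'$ acts on it.

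We use Abhyankar's lemma \cite[XIII, \S5]{SGA}. \'Etale locally on $X$, a finite \'etale cover of $X\setminus B$ is a disjoint union of quotients of a Kummer cover $y_j\mapsto y_j^k$, $j\le a$, by subgroups $\Gamma\subset\mu_k^a$. So $X_1\to X$ is locally the pullback of a disjoint union of maps $(\A^m/\Gamma)\times T\to\A^m\times T$. Thus $(X_1,B_1)$ is locally trivial. Apply Lemma~\ref{lem:loc}, noting that the resolution is equivariant and leaves the smooth scheme $X_1\setminus B_1$ unchanged.
\end{proof}

\begin{lemma}\label{lem:tower}
Let $U_0=T$. For $1\le i\le n$ let $U_i=(U_{i-1}\times\A^1)\setminus Z_i$, where $Z_i$ is a closed subscheme, finite \'etale of degree at least $2$ over $U_{i-1}$. Let $Y\to U_n$ be finite \'etale of degree $D\geq1$. Then there is a smooth projective morphism $\X\to T$ containing $Y$ as an open subset that is dense in every fiber.
\end{lemma}
\begin{proof}
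We first show by induction that each $U_i$ has a compactifiable torsor under some finite group. For $i=0$ take $T$ itself.

Let $\widetilde U=X\setminus B$ be such a $G$-torsor over $U_{i-1}$. Apply Lemma~\ref{lem:cover} to the torsor of orderings of the fibers of $Z_i$. This lets us assume that $Z_i$ splits over $\widetilde U$ into disjoint sections, which $G$ permutes. Together with the section $\infty$ we get $k\ge3$ disjoint sections of $\widetilde U\times\PP^1$. They define an equivariant morphism $\widetilde U\to M_{0,k}$.

We claim that it extends to a morphism $X\to\overline M_{0,k}$. The cross-ratios embed $\overline M_{0,k}$ in a product of projective lines \cite{GHP}. So it is enough to extend a morphism $\lambda\colon\widetilde U\to\PP^1\setminus\{0,1,\infty\}$ to a morphism $X\to\PP^1$.

In the completed local ring of a point of $X$, write $\lambda=\alpha/\beta$ with $\alpha,\beta$ coprime. Each of $\alpha$, $\beta$ and $\beta-\alpha$ is a unit times a monomial in $y_1,\dots,y_a$. Suppose that neither $\alpha$ nor $\beta$ is a unit. Then some $y_j$ divides $\beta-\alpha$, and by coprimality it divides neither $\alpha$ nor $\beta$. Modulo $y_j$, two nontrivial coprime monomials would then agree up to a unit, which is impossible. So $\lambda$ or $1/\lambda$ is regular at the point, proving the claim.

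Let $X_1\to X$ be the pullback of the universal stable curve \cite{Knu}. It is reduced and projective over $T$, and $G$ acts on it. Let $B_1$ be the union of the marked sections and the preimage of $B$. Then
\[
X_1\setminus B_1=\widetilde U\times_{U_{i-1}}U_i .
\]
The pair $(X_1,B_1)$ is locally trivial. Indeed, near a smooth point of a fiber, $X_1$ is \'etale over $X\times\A^1$, and a marked section through the point can be taken to be $X\times\{0\}$. Near a node there is no marked section, and $X_1$ is given \'etale locally by $\xi\eta=\tau$, where the function $\tau$ on $X$ vanishes only on $B$. After absorbing a unit into $\xi$, the function $\tau$ is a monomial in $y_1,\dots,y_a$, so the equation does not involve $T$. Lemma~\ref{lem:loc} completes the induction.

Now apply Lemma~\ref{lem:cover} to the $\Sym_D$-torsor of orderings of the fibers of $Y\to U_n$. We obtain a good pair $(X,B)$ with an action of $G\times\Sym_D$ such that $Y=(X\setminus B)/G_1$, where $G_1=G\times\Sym_{D-1}$. The quotient $X/G_1$ is projective over $T$. It contains $Y$ as a smooth open subset, dense in every fiber.

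The pair $(X/G_1,\emptyset)$ is locally trivial. To see this, let $x\in X$ have stabilizer $\Gamma\subset G_1$, and let $\Theta$ be the tangent space at $x$ to the fiber of $X\to T$. Lift $\Theta^*$ equivariantly to functions vanishing at $x$ on a $\Gamma$-stable affine neighborhood $O$. This gives an equivariant $T$-morphism $O\to\Theta\times T$ that is \'etale at $x$. The two maps
\[
X/G_1\longleftarrow O/\Gamma\longrightarrow(\Theta/\Gamma)\times T
\]
induce isomorphisms of completed local rings at the image of $x$, so they are \'etale there. By Lemma~\ref{lem:loc} we can take $\X=\mathcal R(X/G_1,\emptyset)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Put $P_{n+1}=F_w(1,z_1,\dots,z_{n+1})$. Let $\Delta_n$ be the resultant in $z_{n+1}$ of $P_{n+1}$ and its derivative, taken with formal degrees $D$ and $D-1$. Up to sign, it is the leading coefficient times the discriminant. If $\Delta_n$ vanishes on $W\times\C^n$, then no $F_w$ is admissible and we take $h=1$.

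Otherwise, for $i=n,\dots,1$, put
\[
P_i=z_i(z_i-1)\Delta_i,
\]
regarded as a polynomial in $z_i$ over the domain $\C[W][z_1,\dots,z_{i-1}]$. Let $\Delta_{i-1}$ be its leading coefficient times the first nonzero principal subresultant coefficient of $P_i$ and $\partial P_i/\partial z_i$. These coefficients are minors of the Sylvester matrix, and the index of the first nonzero one is the degree of the greatest common divisor \cite[\S4.2]{BPR}. So wherever $\Delta_{i-1}\neq0$, the polynomial $P_i$ has its generic degree and its generic number of distinct roots. This number is at least $2$.

If $\Delta_i$ is represented by a polynomial in $(w,z)$ of total degree $\delta$, then $\Delta_{i-1}$ is represented by one of degree at most $2(\delta+2)^2$. Hence $h=\Delta_0$ has degree $(D+e)^{O(1)}$. It is nonzero on $W$ by construction.

Let $T\to W\setminus\ZZ(h)$ be a resolution. Put $U_0=T$ and $U_i=\{P_i\neq0\}\subset U_{i-1}\times\A^1$. Then $\Delta_{i-1}$ is invertible on $U_{i-1}$. Since $U_{i-1}$ is normal, the monic squarefree part of $P_i$ has regular coefficients on $U_{i-1}$. At every point it has the same roots as $P_i$, and their number equals its degree. Its zero scheme $Z_i$ is therefore finite \'etale over $U_{i-1}$.

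Likewise $Y=\{P_{n+1}=0\}\subset U_n\times\A^1$ is finite \'etale over $U_n$. Let $\X\to T$ be given by Lemma~\ref{lem:tower}. Each fiber $Y_t$ is a nonempty open subset of $\ZZ(F_t)$ and is dense in $\X_t$. If $F_t$ is admissible, then $\X_t$ is irreducible and birational to $\ZZ(F_t)$. Since $T$ is connected, one such $t$ forces all fibers to be connected.
\end{proof}

\subsubsection{Counting on the Severi variety}
The first lemma is a form of Theorem~\ref{thmx:BP} in which the polynomial to be tested may depend on the subvariety reached so far. The induction goes back to Heintz \cite{Heintz}.

\begin{lemma}\label{lem:count}
Let $V\subset\C^N$ be an algebraic set of dimension at most $p$. Suppose that for each subvariety $W\subset V$ we are given a polynomial $h_W$ of degree at most $e$, not identically zero on $W$. Put $W^\circ=W\setminus\ZZ(h_W)$. Then there is a finite set $\mathcal W$ of subvarieties with
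\[
V=\bigcup_{W\in\mathcal W}W^\circ,\qquad\sum_{W\in\mathcal W}\deg W\le\deg V\cdot(e+1)^p .
\]
\end{lemma}
\begin{proof}
We may assume that $V$ is irreducible. The case $p=0$ is clear. In general, $V\cap\ZZ(h_V)$ has dimension at most $p-1$, and degree at most $e\deg V$ by B\'ezout's inequality. Apply induction to this set and add $V$ to the resulting collection. Since $1+e(e+1)^{p-1}\le(e+1)^p$, the bound follows.
\end{proof}

\begin{lemma}\label{lem:cramer}
Let $W\subset\C^N$ be a subvariety. Let $\mathbf M(w)$ be a matrix with $q$ columns whose entries are polynomials of degree at most $e$, and let $\pi$ be a coordinate projection of $\C^q$. There are a polynomial $h$ of degree at most $2q^2e$, not identically zero on $W$, and polynomial vectors of degree at most $qe$ that form a basis of $\pi(\ker\mathbf M(w))$ for every $w\in W\setminus\ZZ(h)$.
\end{lemma}
\begin{proof}
Let $\delta$ be a minor of largest size that is not identically zero on $W$. Cramer's rule gives vectors of degree at most $qe$ that form a basis of the kernel at all points of $W$ where $\delta\neq0$. Among their projections choose a maximal subset that is linearly independent over $\C(W)$. Let $\delta'$ be a minor witnessing this independence, and put $h=\delta\delta'$. (An empty minor equals $1$.)
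\end{proof}

For $f\in R_d$ write $f_j=\partial f/\partial Y_j$, and put
\[
\Lambda(f)=\{a\in R_d\mid af_1,\,af_2\in f_0R_d+fR_{d-1}\}.
\]

\begin{lemma}\label{lem:nodal}
Let $f\in R_d$, $d\geq2$, be irreducible and define a nodal curve $\Gamma$. Let $C$ be its normalization and $E$ the pullback of $\OO(1)$. Then $a\mapsto a/f_0$ is a surjection $\Lambda(f)\to H^0(C,E)$ with kernel $\C f$.
\end{lemma}
\begin{proof}
The form $f_0$ is nonzero, because an irreducible form of degree at least $2$ is not binary. So $f_0$ does not vanish identically on $\Gamma$. The three partial derivatives generate the unit ideal at smooth points of $\Gamma$, and the maximal ideal $\mathfrak m$ at nodes. At a node, a rational function $s$ is regular on both branches if and only if $s\mathfrak m\subset\OO_\Gamma$.

Hence a rational section $s$ of $E$ is regular on $C$ if and only if $sf_0,sf_1,sf_2\in H^0(\Gamma,\OO(d))=R_d/\C f$. Writing $a$ for a lift of $sf_0$ gives the lemma.
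\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $O(v^2)$ possibilities for the genus $g\le g_0$ and the degree $D\le v$ in Proposition~\ref{prop:curve}, so we may fix both. Put
\[
d=2g_0+v+1,\qquad k=d-g+2 .
\]
By \eqref{eq:severi}, the set $V_{d,g}$ has dimension $O(v)$ and degree $v^{O(v)}$.

\emph{Step 1: bases of sections.} The space $\Lambda(f)$ is a coordinate projection of the kernel of a matrix with $O(d^2)$ columns and entries linear in $f$. Apply Lemma~\ref{lem:cramer} on every subvariety of $V_{d,g}$, and then Lemma~\ref{lem:count}. We obtain a cover of $V_{d,g}$ by sets $W^\circ$, $W\in\mathcal W$, with
\begin{equation}\label{eq:step1}
\sum_{W\in\mathcal W}\deg W\le v^{O(v)} .
\end{equation}
On each $W^\circ$, the space $\Lambda(f)$ has a basis that is polynomial in $f$ of degree $v^{O(1)}$. Keep only those $W$ for which this basis has $k$ elements $b_1,\dots,b_k$. For $m\in\C^k$ write $b(m)=\sum_l m_lb_l(f)\in R_d$.

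\emph{Step 2: the families.} Fix such a $W$, and let $V'=W\times(\C^k)^{n+4}$. Then $\deg V'=\deg W$ and $\dim V'=O(v)$. To a point $w=(f,t_0,\dots,t_{n+1},u_0,u_1)$ of $V'$ we attach three vector spaces:
\begin{align*}
M_w&=\{m\in\C^k\mid b(m)b(u_1)-b(m')b(u_0)\in fR_d\text{ for some }m'\in\C^k\},\\
Q_w&=\Bigl\{\sum_i m_i\otimes X_i\in M_w\otimes S_1\Bigm|\sum_ib(m_i)b(t_i)\in fR_d\Bigr\},\\
J_w&=\{\Phi\in S_D\mid M_w\otimes\Phi\subset Q_w\cdot S_{D-1}\}.
\end{align*}
Given polynomial bases of degree $v^{O(1)}$ for the preceding spaces, each of these is a coordinate projection of the kernel of a matrix whose size and entry degrees are $v^{O(1)}$. For $J_w$, the unknowns are $\Phi$ and, for each basis vector $m$ of $M_w$, the coefficients in $S_{D-1}$ that express $m\otimes\Phi$ through the basis of $Q_w$. Their number is $v^{O(1)}$, because $\dim S_D=\binom{D+n+1}{n+1}$.

Let $W'\subset V'$ be any subvariety. Three applications of Lemma~\ref{lem:cramer} give a polynomial $h'$, nonzero on $W'$, and a polynomial basis of $J_w$ on $W'\setminus\ZZ(h')$, all of degree $v^{O(1)}$. If this basis consists of a single form $F_w$, let $h''$ be the polynomial given by Proposition~\ref{prop:family}. Otherwise let $h''=1$.

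Apply Lemma~\ref{lem:count} with $h_{W'}=h'h''$. It covers $V'$ by at most $\deg W\cdot v^{O(v)}$ sets $W'^\circ$, and Proposition~\ref{prop:family} attaches at most one smooth family to each. By \eqref{eq:step1}, there are $v^{O(v)}$ families in all.

\emph{Step 3: every $X$ occurs.} Let $X\in\mathcal P_n(v)$ have data $F,C,A,L,x_i$ as in Proposition~\ref{prop:curve}, with the given $g$ and $D$. Choose a divisor $E$ of degree $d$ on $C$. It is very ample, and a general net in $|E|$ maps $C$ birationally onto a nodal plane curve $\ZZ(f)$ of degree $d$. So $f\in W^\circ$ for some $W\in\mathcal W$.

By Lemma~\ref{lem:nodal} and Riemann--Roch, $\dim\Lambda(f)=k$. Hence this $W$ was kept, and
\[
\theta\colon\C^k\to H^0(C,E),\qquad\theta(m)=b(m)/f_0,
\]
is surjective.

The divisors $E-A$ and $E-L$ have degree at least $2g+1$. Choose sections $p_0,p_1$ of $E-A$ without common zero. Choose nonzero sections $\alpha$ of $A$ and $\beta$ of $E-L$. Then choose $t_i,u_j\in\C^k$ with
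\[
\theta(t_i)=\beta x_i,\qquad\theta(u_j)=\alpha p_j .
\]
This defines a point $w\in V'$.

We have $m\in M_w$ if and only if $\theta(m)p_1\in p_0H^0(C,E)$. Since $p_0$ and $p_1$ have no common zero, this means $\theta(m)\in p_0H^0(C,A)$. Thus $\psi=\theta/p_0$ maps $M_w$ onto $H^0(C,A)$, and $Q_w$ is the full preimage of $Q$ under $\psi\otimes1$.

In particular $Q_w$ contains $(\ker\psi)\otimes S_1$. So $Q_w\cdot S_{D-1}$ is the full preimage of $Q\cdot S_{D-1}$ in $M_w\otimes S_D$. Now \eqref{eq:recover} gives $J_w=\C F$.

The point $w$ lies in one of the sets $W'^\circ$ of Step 2. There the basis of $J_w$ is a single form $F_w$, which is a nonzero multiple of the admissible form $F$. Hence $X$ is birational to a fiber of the family attached to $W'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gt}}
The lower bound uses the following example, of a type first constructed by Livn\'e \cite{Liv}.

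\begin{thmx}\cite{Hir}\label{thmx:Hir}
Let $\ell_1,\dots,\ell_6$ define the lines joining four points of $\PP^2$ in general position. The field obtained from $\C(\PP^2)$ by adjoining fifth roots of all $\ell_i/\ell_j$ is the function field of a smooth projective surface $\Sigma$ whose universal cover is the unit ball in $\C^2$.
\end{thmx}

\begin{lemma}\label{lem:groups}
There is a constant $\kappa$ such that, for every $m$, the group $\Gamma=\pi_1(\Sigma)$ has at least $(m-1)!/\kappa^{\kappa m}$ pairwise non-isomorphic subgroups of index $m$.
\end{lemma}
\begin{proof}
Three of the six lines are concurrent, so $\Sigma$ maps onto the Fermat quintic curve. Thus $\Gamma$ surjects onto a subgroup of finite index in a surface group of genus $6$, and hence onto the free group of rank $2$.

Let the first free generator act on $\{1,\dots,m\}$ by the cycle $(1\,2\cdots m)$, and the second by an arbitrary permutation. The stabilizer of $1$ determines that permutation. So $\Gamma$ has at least $m!$ subgroups of index $m$.

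Give $\Sigma$ its complex hyperbolic metric. Choose $\varepsilon>0$ with $10\varepsilon$ smaller than the injectivity radius, and a finite $\varepsilon$-dense set $P\subset\Sigma$. Let $\kappa$ be its cardinality. Fix a subgroup $\Gamma'$ of index $m$, with covering $\Sigma'\to\Sigma$. The preimage $P'$ of $P$ is $\varepsilon$-dense in $\Sigma'$ and has $\kappa m$ points.

Suppose that $\Gamma''\subset\Gamma$ has index $m$ and is isomorphic to $\Gamma'$. By Mostow rigidity the two covering spaces are isometric. So there is a Riemannian covering $u\colon\Sigma'\to\Sigma$ whose image on fundamental groups is conjugate to $\Gamma''$.

For each $x\in P'$ record a point of $P$ within distance $\varepsilon$ of $u(x)$. Two Riemannian coverings with the same record are everywhere within distance $4\varepsilon$, and hence homotopic. So $\Gamma''$ lies in one of at most $\kappa^{\kappa m}$ conjugacy classes. Each class has at most $m$ members, and the lemma follows.
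\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gt}]
Let $X\in\mathcal G_n(v)$. After blowing up, the moving part $L$ of $|r_nK_X|$ is base point free. It defines a birational morphism by Theorem~\ref{thmx:HM}, and
\[
\vol(K_X+(n+3)L)\le(1+(n+3)r_n)^n\,v .
\]
Theorem~\ref{thm:main} now gives $\nu(\mathcal G_n(v))\le v^{Cv}$.

Let $q\colon\X\to T$ be a smooth family with one fiber in $\mathcal G_n(v)$. By Siu's theorem \cite{Siu} the plurigenera of the fibers are constant. So all fibers have the same volume, and the sheaves $q_*\omega_{\X/T}^{m}$ are locally free and commute with base change. Their direct sum is a finitely generated algebra \cite{BCHM}. Its relative $\operatorname{Proj}$ is the family of canonical models of the fibers, and it defines a morphism $T\to\M_n(v)$ \cite{KolFam}. Thus $\M_n(v)$ is the union of $\nu(\mathcal G_n(v))$ irreducible subsets, and $\iota_n(v)\le\nu(\mathcal G_n(v))$.

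Manifolds with ample canonical bundle form an open subset of $\M_n(v)$, whose connected components are their deformation types. This subset has at most $\iota_n(v)$ irreducible components. The deformation type determines the diffeomorphism type, which determines the fundamental group. It therefore remains to exhibit $v^{cv}$ fundamental groups.

Let $X_1\subset\Sigma\times\PP^n$ be a smooth intersection of two sufficiently ample divisors. Then $X_1$ has dimension $n$ and ample canonical bundle, and $\pi_1(X_1)=\Gamma$ by the Lefschetz theorem. Its connected \'etale covers of degree $m=\lfloor v/\vol(X_1)\rfloor$ have ample canonical bundle and volume at most $v$. By Lemma~\ref{lem:groups} they realize at least $v^{cv}$ fundamental groups when $v$ is large.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:degree} and \ref{cor:CY}}
\begin{proof}[Proof of Corollary~\ref{cor:degree}]
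Let $X$ be a resolution of a member of $\mathcal C$, and let $L$ be the pullback of a hyperplane. Put $a=N-n$, so that $a<D$. A general curve section is nondegenerate of degree $D$ in $\PP^{a+1}$. By Castelnuovo's bound its geometric genus $g$ is at most $D^2/(2a)$. For $B=K_X+(n+3)L$, adjunction gives
\[
B\cdot L^{n-1}=2g-2+4D\le5D^2/a .
\]
We also have $\vol(B)\le(B\cdot L^{n-1})^n/(L^n)^{n-1}$. For nef $B$ this is the Khovanskii--Teissier inequality, and it extends to big $B$ by Fujita approximation \cite[\S1.6 and \S11.4]{Laz}. So $X\in\mathcal P_n(5^nD^{n+1}/a^n)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CY}]
Let $B$ be the given divisor on $Y\in\mathcal C$, and take $m$ from Theorem~\ref{thmx:Birkar}. Choose a resolution $X\to Y$ on which the moving part $L$ of $|mB|$ is base point free. Pushing forward sections gives
\[
\vol(K_X+(n+3)L)\le\vol(K_Y+(n+3)mB)\le((n+3)m)^nv .
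\]
Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:IS}}
We divide a parameter space for maps into $v^{O(v)}$ pieces. Maehara's rigidity argument \cite{Mae} then shows that each piece accounts for at most one subfield.

\begin{proof}[Proof of Theorem~\ref{thm:IS}]
Put $r=r_n$ and $V=H^0(X,rK_X)^{n+2}$. Since $|rK_X|$ is birational, $h^0(rK_X)\le r^nv+n$. So $V$ is an affine space of dimension $O(v)$.

Let $\C(Y)\in\mathrm{IS}(X)$, with $Y$ smooth and projective. Pluricanonical forms pull back injectively, so $\vol(Y)\le v$. Hence $n+2$ general sections of $rK_Y$ map $Y$ birationally onto a hypersurface with an admissible equation of degree $D\le r^nv$. Their pullbacks form a point of $V$, which we say \emph{represents} $\C(Y)$. We may fix $D$.

For $w\in V$ let $J_w=\{\Phi\in S_D\mid\Phi(w)=0\text{ in }H^0(X,DrK_X)\}$. This is the kernel of a matrix with $v^{O(1)}$ columns and entries of degree $D$ in $w$. At a representing point, $J_w$ is spanned by the admissible equation. As in Step 2 of the proof of Theorem~\ref{thm:main}, we apply Lemma~\ref{lem:cramer}, Proposition~\ref{prop:family} and Lemma~\ref{lem:count}. They cover $V$ by $v^{O(v)}$ pieces. Each piece that contains a representing point comes with a smooth family $\X\to T$.

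Suppose that two points of one piece represent subfields $\C(Y_0)$ and $\C(Y_1)$. Lift them to points $t_0,t_1\in T$, and replace $T$ by the normalization of an irreducible curve through both. The sections given by $t\in T$ define a rational map $X\times T\dashrightarrow\X$ over $T$. Over $t_i$ it restricts to the dominant map $X\dashrightarrow\X_{t_i}$ corresponding to $\C(Y_i)$. In particular it is dominant.

Extend the family to a morphism $q\colon\overline\X\to\overline T$ of smooth projective varieties. Pullback of pluricanonical forms gives an injection
\[
\mathcal E=q_*\omega^{r}_{\overline\X/\overline T}\longrightarrow H^0(X,rK_X)\otimes\OO_{\overline T}.
\]
Kawamata's semipositivity theorem \cite{Kaw} states that $\mathcal E$ is nef. So the saturation of its image is a subbundle of nonnegative degree in a trivial bundle. The corresponding map from $\overline T$ to a Grassmannian is therefore constant. In other words, the saturation is $E_0\otimes\OO_{\overline T}$ for a fixed subspace $E_0$ of dimension $\operatorname{rank}\mathcal E$.

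By invariance of plurigenera, the fiber of $\mathcal E$ at $t_i$ is $H^0(Y_i,rK_{Y_i})$. It maps injectively into $E_0$, and hence onto $E_0$. So both subfields are generated by the ratios of elements of $E_0$, and they are equal.
\end{proof}

\section{Open problems and future work}\label{sec:open}
\begin{enumerate}[1.]
\item Does $\log\iota_n(v)/(v\log v)$ converge, and if so, what is the limit?
\item The examples in the lower bound have large fundamental groups. Is the number of components of $\M_n(v)$ that contain simply connected manifolds at most $2^{O(v)}$?
\item Is there a version of Theorem~\ref{thm:gt} for stable pairs, or for real deformation types?
\item We do not know whether Corollary~\ref{cor:CY} and Theorem~\ref{thm:IS} are tight. What are the true orders of growth?
\end{enumerate}

\end{document}
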